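# DYNAMIC FRACTURE ALONG A CURVED PATH: FORMULATION OF THE PROBLEM AND GLOBAL EXISTENCE UNDER GRIFFITH'S CRITERION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a bounded, plane, isotropic elastic body in which a crack runs along a given smooth curve. We formulate Griffith's criterion for solutions of finite energy, as a kinetic relation for the measures by which energy and momentum fail to be conserved at the tip. We prove that all data of finite energy admit a solution satisfying this criterion and the exact energy balance, for all times or until the crack has crossed the body. No smoothness constraint is placed on the motion of the tip. The proof controls the effect on the tip of the waves it has emitted, and deduces the pointwise convergence of the speeds of approximate cracks.

## 0. INTRODUCTION

We study the equations of plane elastodynamics
$$u_{tt}-\operatorname{div}\sigma(u)=f \tag{0.1}$$
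in a body cut by a crack whose faces carry no traction. The crack grows along a given curve, and the arclength position $s(t)$ of its tip is unknown. The equations do not determine $s$. Neither does the energy balance, which a crack at rest always satisfies. The classical closure is *Griffith's criterion*
$$\dot s\ge0,\qquad G\le\kappa,\qquad \dot s\,(G-\kappa)=0, \tag{0.2}$$
where $G$ is the dynamic energy release rate and $\kappa$ is the toughness.

For a semi-infinite straight crack in an unbounded body, Kostrov [15], Eshelby [12] and Freund [13] found formulas for $G$ which turn (0.2) into an ordinary differential equation. The mathematical theory has mostly dealt with a *given* motion. Dal Maso and Larsen [6] constructed weak solutions for arbitrary growing cracks. For smooth motions, uniqueness and energy identities are due to Nicaise and Sändig [18], Dal Maso and Lucardesi [10], Caponi [3], and Caponi, Lucardesi and Tasso [4].

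Less is known about the coupled problem. It was solved for the one-dimensional peeling test by Dal Maso, Lazzaroni and Nardini [9]; see [16] for debonding in higher dimension. For cracks in two dimensions, the closest results are those of Dal Maso, Larsen and Toader [7], [8], extended to viscoelasticity by Cianci [5]. They impose a priori bounds on higher derivatives of $s$, and replace (0.2) by the energy balance and a weak maximal dissipation condition within this class. In [8] the path is also allowed to vary. To our knowledge, global existence under (0.2) itself along a curved path has remained open.

We settle this question for every smooth path and all data of finite energy (Theorem 4.2). The plan comes from LeFloch's work [17] on subsonic phase boundaries, which builds on Abeyaratne and Knowles [1]. There the kinetic relation prescribes the dissipation measure carried by the front. It reduces to a monotone equation between the speed and a single incoming quantity. One then passes to the limit by proving that the speeds of approximate fronts converge pointwise. For a crack, the incoming quantity will be a vector $\Phi(t)$. The bound on the total variation of the speed used in [17] is not available, and we replace it by a compactness property of $\Phi$.

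Two difficulties come from the curvature. Waves emitted by the tip are reflected by the crack faces, arbitrarily often in a short time. Moreover, for data of finite energy, the tip may come arbitrarily close to the Rayleigh speed, where it resonates with surface waves.

Section 1 gives the formulation. Section 2 studies the operators relating traction and opening along the path. Section 3 shows that $G$ exists for every Lipschitz motion, and gives an estimate that is uniform in the motion. Section 4 constructs the solution.

## 1. MATHEMATICAL FORMULATION OF THE PROBLEM

We choose units in which the density and the speed of longitudinal waves equal 1, so that
$$\sigma(u)=(1-2c_S^2)(\operatorname{div}u)\,I+c_S^2(\nabla u+\nabla u^T),\qquad 0<c_S<1 .$$
The Rayleigh speed is $c_R\in\,]0,c_S[$. We set
$$W=\tfrac12\sigma:\nabla u,\qquad e=\tfrac12|u_t|^2+W,\qquad \mathcal L=\tfrac12|u_t|^2-W .$$

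Let $\Omega\subset\mathbb R^2$ be a bounded domain. The path $\Gamma$ is a $C^\infty$ embedded arc $\gamma:\,]x_-,x_+[\,\to\Omega$, parametrized by arclength $x$, which cuts $\Omega$ into two Lipschitz domains. The jump of $u$ across $\Gamma$ is $[u]$, and gradients are taken on each side of $\Gamma$. The displacement is held fixed on a part $\partial_D\Omega$ of the boundary, and the rest is free. The data are
$$s_0\in\,]x_-,x_+[,\quad u_0\in H^1(\Omega\setminus\Gamma),\quad u_1\in L^2(\Omega),\quad f\in L^1_{loc}([0,\infty[,L^2(\Omega)), \tag{1.1}$$
with $[u_0]=0$ for $x>s_0$. The toughness $\kappa(x,v)$ is continuous and positive on $]x_-,x_+[\,\times[0,c_R]$, and non-decreasing in the speed $v$. Griffith's own case is a constant $\kappa$.

A *motion* is a Lipschitz function $s$ with $0\le\dot s\le c_R$. A *weak solution* for this motion on $[0,T[$ is a function $u$ with the following properties:

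- $(u,u_t)$ is locally bounded in time with values in $H^1(\Omega\setminus\Gamma)\times L^2(\Omega)$;
- $u=u_0$ on $\partial_D\Omega$, and $[u]=0$ for $x>s(t)$;
- for every piecewise $H^1$ function $\phi$, compactly supported in $0<t<T$, with $\phi=0$ on $\partial_D\Omega$ and $[\phi]=0$ for $x>s(t)$,
$$\iint u_t\cdot\phi_t-\sigma(u):\nabla\phi+f\cdot\phi=0. \tag{1.2}$$

Then $(u,u_t)$ is weakly continuous in time, and we require it to start from $(u_0,u_1)$. For a crack at rest, it is classical that the solution is unique, is strongly continuous, satisfies the energy identity, and propagates with speed at most 1.

We define the energy release rate by the defects in two conservation laws. We say that $G\in L^1_{loc}$ is the *energy release rate* of $(u,s)$ if
$$\iint e\,\zeta_t-\sigma u_t\cdot\nabla\zeta+\zeta f\cdot u_t=\int G\,\dot s\;\zeta(t,\gamma(s))\,dt, \tag{1.3}$$
$$\iint u_t\cdot(\nabla u\,Z_t)-\sigma:(\nabla u\,\nabla Z)-\mathcal L\operatorname{div}Z+f\cdot(\nabla u\,Z)=-\int G\;Z(t,\gamma(s))\cdot\gamma'(s)\,dt . \tag{1.4}$$
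These must hold for all smooth functions $\zeta$, and all smooth vector fields $Z$ tangent to $\Gamma$, with compact support in $]0,T[\,\times\Omega$. Identity (1.4) is the weak form of the dynamic $J$-integral [13]. It determines $G$ also when the tip is at rest.

We call $(u,s)$ an *admissible solution* if $s(0)=s_0$, $u$ is a weak solution with $(u,u_t)$ strongly continuous, $G$ exists, and for almost every $t$
$$\dot s<c_R,\qquad G\le\kappa(s,\dot s),\qquad \dot s\,\big(G-\kappa(s,\dot s)\big)=0 . \tag{1.5}$$
We also require, for every $t$, the energy balance
$$\int_\Omega e(t)+\int_0^t\kappa(s,\dot s)\,\dot s=\int_\Omega e(0)+\int_0^t\!\!\int_\Omega f\cdot u_t . \tag{1.6}$$

**Remark 1.1.** As in [8], contact between the crack faces is not taken into account.

## 2. THE OPERATORS ALONG THE PATH

Up to and including Theorem 4.1 we work in a *model geometry*:
$$\Omega=\mathbb R^2,\qquad\gamma'=(\cos\vartheta,\sin\vartheta),\qquad\vartheta(0)=0,\qquad\vartheta'\in C_c^\infty(]-20,20[),\qquad\|\vartheta'\|_{C^1}\le\delta . \tag{2.1}$$
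The small constant $\delta$ depends only on $c_S$. We use the coordinates $X=\gamma(x)+ye_2$, in which the coefficients of (0.1) depend only on $\vartheta(x)$. Jumps and tractions are written in the frame formed by the tangent and the normal. The *speed* of a frequency $e^{i(\omega t+kx)}$ is $v=-\omega/k\in\mathbb R\cup\{\infty\}$.

For $\operatorname{Re}z=\beta\ge1$, let $\mathcal A_z(w,\phi)=\int z^2w\cdot\bar\phi+\sigma(w):\nabla\bar\phi$ on $H^1(\mathbb R^2\setminus\Gamma)$. By Korn's inequality,
$$\operatorname{Re}\big(\bar z\,\mathcal A_z(w,w)\big)\ge c\,\beta\,\big(\|\nabla w\|^2+|z|^2\|w\|^2\big). \tag{2.2}$$
Hence the equation "$\mathcal A_z(w,\phi)=\langle h,[\phi]\rangle$ for all $\phi$" can be solved for $w$ when either $h$ or $[w]$ is given. The traction of $w$ is $-h$. We write
$$h=\Lambda(z)[w],\qquad [w]=N(z)h .$$
Both operators are bounded from $H^{1/2}$ to $H^{-1/2}$ by a fixed power of $|z|$. They are the Laplace transforms of operators $\Lambda$ and $N$ in the variables $(t,x)$, whose kernels are supported in $|x-x'|\le2(t-t')$. For a straight path we denote them by $\Lambda_0$ and $N_0$.

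The following factorization is that of Kostrov and Freund, in the form that we need. We set $\partial_R=\partial_t+c_R\partial_x$.

**Lemma 2.1.** *One has $\Lambda_0=\Lambda_+\Lambda_-$, where $\Lambda_\pm$ are diagonal convolution operators, homogeneous of order $1/2$, with the following properties.*

1) *The kernels of $\Lambda_\pm$ and of their inverses are supported in $\{c_Rt\le\pm x\le t\}$. Their symbols are smooth for $\pm v\notin[c_R,1]$.*

2) *$\Lambda_+=\Lambda_*\partial_R$. The kernel of $\Lambda_*$ is supported in $\{c_St\le x\le t\}$, and its symbol is smooth and invertible for $v\notin[c_S,1]$.*

3) *Let $h$ be smooth, equal to 0 near $-\infty$ and to 1 near $+\infty$. For $0\le v<c_R$ and $j=1,2$,*
$$\int\Lambda_{+,j}\big[h(x-vt)\big]\;\partial_x\Lambda_{-,j}^{-1}\big[1-h(x-vt)\big]\,dx=-\tfrac12\,g_j(v). \tag{2.3}$$
*The function $g_j$ is continuous, strictly decreasing, and comparable with $c_R-v$.*

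**Proof.** The usual computation with potentials [13] gives the diagonal symbol $|k|L_j(-z^2/k^2)$ for $\Lambda_0$, where
$$L_j(q)=\frac{c_S^4}{2}\,\frac{4\alpha_1\alpha_2-(1+\alpha_1^2)^2}{q\,\alpha_j},\qquad\alpha_1=\sqrt{1-q/c_S^2},\qquad\alpha_2=\sqrt{1-q}.$$
The function $L_j$ is holomorphic off $[c_S^2,\infty[$. Taking $\phi=w$ in the equation for one Fourier mode shows that $\operatorname{Im}L_j<0$ when $\operatorname{Im}q>0$. Moreover $L_j$ is positive for $q<c_R^2$, negative on $]c_R^2,c_S^2[$, and purely imaginary on $]1,\infty[$.

Put $n_j(r)=-\pi^{-1}\arg L_j(r^2+i0)\in[0,1]$. It equals 1 on $]c_R,c_S[$ and $1/2$ on $]1,\infty[$. The Herglotz representation of $\log L_j$ reads
$$L_j(v^2)=L_j(0)\exp\Big(-\int_{c_R}^\infty\frac{2v^2\,n_j(r)\,dr}{r(r^2-v^2)}\Big).$$
We may therefore take
$$\Lambda_{\pm,j}=L_j(0)^{1/2}\,(z\pm ik)^{1/2}\exp\Big(\int_{c_R}^1\frac{n_j(r)}{r}\,\frac{z\,dr}{z\pm irk}\Big). \tag{2.4}$$

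This function is holomorphic in the tube where $\operatorname{Re}(z\pm irk)>0$ for all $r\in[c_R,1]$. Up to a constant, the real part of the exponent is $-\int n_j\,d\log|z\pm irk|$, and $|z\pm irk|$ is monotone on at most two intervals. So (2.4) and its inverse are bounded by powers of $|(z,k)|$ and of the inverse distance to the boundary of the tube. The Paley–Wiener theorem for cones [20] gives 1).

In $\Lambda_+$, the interval $]c_R,c_S[$ contributes the factor $\frac{c_S}{c_R}\frac{z+ic_Rk}{z+ic_Sk}$. The same argument then gives 2).

By (2.4), $\Lambda_{\pm,j}$ acts on functions of $x-vt$ as a positive constant times $(\pm\partial_x)^{1/2}$. The ratio of the two constants is
$$g_j(v)=\Big(\frac{1-v}{1+v}\Big)^{1/2}\exp\Big(-\int_{c_R}^1\frac{2v\,n_j(r)}{r^2-v^2}\,dr\Big),$$
which has the stated properties. The two half-integrals are adjoint to each other, so the integral in (2.3) equals $-g_j\int hh'=-g_j/2$. ∎

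We set $g_j(c_R)=0$ and
$$\mathcal G(v,\Phi)=\tfrac12\big(g_1(v)\Phi_1^2+g_2(v)\Phi_2^2\big).$$

**Lemma 2.2.** *Microlocally in the region $|v|<c_S$, the operator $\Lambda-\Lambda_0$ is a classical pseudodifferential operator of order 0. Its principal symbol is $\vartheta'(x)$ times a function of $(\omega,k)$ that does not depend on the path.*

**Proof.** No characteristic covector of (0.1) lies above this region. So the transmission problem defining $\Lambda$ has the usual elliptic parametrix (cf. Taylor [19]), and the principal symbol of $\Lambda$ is that of $\Lambda_0$. The lower terms are polynomials in the derivatives of $\vartheta$. Invariance under rigid motions and dilations shows that the term of order 0 is linear in $\vartheta'$. ∎

The next lemma says that a singularity with frequency of speed $v$ travels along $\Gamma$ with speed close to $v$, however often it is reflected. The proof is a variant of the method of complex dilations [2].

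**Lemma 2.3.** *Let $\mathsf K$ be $\Lambda$ or $N$, and let $j=1$ or $j=-1$ respectively. For $x_0\in\mathbb R$ and $0<r\le20$, write $\mathsf K-\mathsf K_0$ as $r^{1-j}\mathsf P$ in the variables $(t/r,(x-x_0)/r)$. Let $\mathcal P(T,x,x')$ be the kernel of $\mathsf P$, where $T=t-t'$.*

*On $\{|T|,|x|,|x'|<10\}$ these kernels are bounded in a fixed Sobolev space, and every covector $(\omega,k,k')$ in their wave front set satisfies*
$$|k+k'|+|T\omega+(x-x')k|\le C\delta\,|(\omega,k)|. \tag{2.5}$$
*Here $C$ depends only on $c_S$, and the corresponding Fourier decay is uniform in $x_0$ and $r$.*

**Proof.** Write $\mathsf K[\vartheta]$ to show the dependence on the angle. By scaling and the finite speed of propagation, we may take
$$\mathsf P=\mathsf P[\vartheta_1]=r^{-1}\big(\mathsf K[\vartheta(x_0)+r\vartheta_1]-\mathsf K_0\big),$$
where $\vartheta_1$ stays in a bounded subset of $C_c^\infty(]-50,50[)$ and $\|\vartheta_1\|_{C^1}\le C\delta$.

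The coefficients of $\mathcal A_z$ are analytic functions of the angle, and (2.2) persists if the angle has an imaginary part smaller than $c\beta/|z|$. Hence $\mathsf P[\vartheta_1](z)$ is holomorphic in $\vartheta_1\in W^{1,\infty}$ as long as
$$\|\operatorname{Im}\vartheta_1\|_\infty\le c\beta/|z| . \tag{2.6}$$
By Cauchy's inequalities, it is bounded there, together with its differential, by a fixed power of $|z|$. This proves the first assertion.

For $|a|<1$, let $\vartheta_a$ be either $\vartheta_1(\cdot+a)$ or $\vartheta_1(e^a\cdot)$. Up to a smooth positive factor, the kernel $\mathcal P_a$ of $\mathsf P[\vartheta_a]$ is the pull-back of $\mathcal P$ by the flow of
$$\partial_x+\partial_{x'}\qquad\text{or}\qquad T\partial_T+x\partial_x+x'\partial_{x'}$$
respectively. We show that, for cutoff functions $\chi(T,x,x')$ and $\chi_0(a)$,
$$J:=\int\chi_0(a)\,e^{-i\eta a}\,\widehat{\chi\mathcal P_a}(\zeta)\,da=O(|\eta|^{-\infty})\qquad\text{when }|\eta|\ge C_1\delta|\zeta| . \tag{2.7}$$
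By the invariance of wave front sets under changes of variables [14], the symbols of the two vector fields are then at most $C_1\delta|\zeta|$ on the wave front set of $\mathcal P$. This gives (2.5).

Given $n$, put $\varrho=n|\eta|^{-1}\log|\eta|$ and $\beta=\frac n{20}\log|\eta|$. Write $\widehat{\chi\mathcal P_a}$ as an integral over $\operatorname{Re}z=\beta$. This costs a factor $e^{\beta T}\le|\eta|^{n/2}$. The part where $|\operatorname{Im}z|>2|\eta|/(C_1\delta)$ is $O(|\eta|^{-\infty})$, by integration by parts in $T$.

In the remaining part, extend $\chi_0$ and $\vartheta_a$ to $|\operatorname{Im}a|\le\varrho$ by their Taylor polynomials of degree $2n$ in $\operatorname{Im}a$. For large $|\eta|$ we have
$$\|\operatorname{Im}\vartheta_a\|_\infty\le C\delta\varrho,\qquad \beta/|z|\ge C_1\delta\varrho/60 .$$
So (2.6) holds if $C_1$ is large, independently of $n$. By Stokes' formula we move the integral in $a$ to the line where $|e^{-i\eta a}|=|\eta|^{-n}$. The $\bar\partial$-term carries a factor $\varrho^{2n}$. Thus $|J|\le C_n|\eta|^{C-n/2}$, which is (2.7). ∎

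## 3. SOLUTIONS FOR A GIVEN MOTION: STABILITY

We take $s_0=0$ and write
$$E=2\int e,\qquad D=\{x<s(t)\},\qquad D'=\{x\ge s(t)\},\qquad m=c_R-\dot s .$$

**Lemma 3.1.** *For every motion and all data of finite energy there is a weak solution such that*
$$E(t)^{1/2}\le E(0)^{1/2}+\int_0^t\|f\|_{L^2}\qquad\text{for all }t\ge0. \tag{3.1}$$
*Two weak solutions with the same data, and possibly different motions, coincide for $|X-\gamma(0)|>t$.*

**Proof.** As in [6], approximate $s$ from below by step functions, solve with a crack at rest on each step, and take a weak limit. This gives (1.2) when $[\phi]$ has compact support in $D$. The general case follows by translating $\phi$ to the left and mollifying.

Outside the cone $|X-\gamma(0)|\le t$ the crack does not change. There the local energy identity follows by mollifying in $t$, and it gives the second assertion. ∎

We first treat *regular loads*. This means that $f\in C_c^\infty(\{t>-1\})$, that $s$ is a motion on $\mathbb R$ with $s(-1)=0$, and that $u$ is *any* weak solution of bounded energy vanishing for $t\le-1$. By the argument just given, $u$ has compact support in space for bounded times. Until Theorem 3.1, constants depend on $f$, $\Gamma$ and the energy bound, but **not on $s$**.

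Let $\varphi=[u]$. Define the traction $\tau$ by
$$\iint u_t\cdot\phi_t-\sigma(u):\nabla\phi+f\cdot\phi=\langle\tau,[\phi]\rangle \tag{3.2}$$
for all piecewise $H^1$ functions $\phi$ with compact support. Then $\varphi\in H^{1/2}_{loc}$ is supported in $\overline D$, and $\tau\in H^{-1/2}_{loc}$ is supported in $D'$. Let $\tau^{in}$ be the traction of the smooth solution in the uncracked plane. A Laplace transform gives
$$\tau=\tau^{in}-\Lambda\varphi,\qquad\varphi=N(\tau^{in}-\tau).$$

A *bump of size $r$* at a point $P_0$ of the $(t,x)$-plane is a function $r^{-2}\phi_0((P-P_0)/r)$. Here $\phi_0$ is supported in the unit ball and bounded in $C^n$, with $n$ large and fixed. On bounded time intervals, such a bump $\phi$ satisfies
$$|\langle\varphi,\phi\rangle|\le C_\epsilon r^{-\epsilon}\quad(\epsilon>0),\qquad|\langle\tau,\phi\rangle|\le Cr^{-1}. \tag{3.3}$$
The first bound holds because $\varphi(t)$ is bounded in $H^{1/2}(\mathbb R)$. The second follows from (3.2), with a lifting of $\phi$ supported in a ball of radius $2r$.

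The central object is
$$F=\psi+\Lambda_+^{-1}\tau,\qquad\text{where }\psi=\Lambda_-\varphi .$$
By Lemma 2.1, $\psi$ is supported in $\overline D$ and $F-\psi$ is supported in $D'$. Moreover
$$\Lambda_+F=\tau^{in}-(\Lambda-\Lambda_0)\varphi,\qquad\Lambda_-^{-1}F=N\tau^{in}-(N-N_0)\tau . \tag{3.4}$$
For a straight path, $F$ is smooth and independent of $s$, and we recover Kostrov's solution. In general $F$ is rough, but we show that it has a good trace on the curve $x=s(t)$.

Fix $c_R<v_1<v_2<c_S$. Let $\theta_1(t)$ be a cutoff equal to 1 for $t\le4$ and to 0 for $t\ge5$. Let $\Pi$ be a multiplier of order 0 whose symbol, at large frequencies, is 1 for $|v|\le v_1$ and 0 for $|v|\ge v_2$. We truncate its kernel to radius $1/10$, which changes it by a smoothing operator. We split $F$ into a slow and a fast part:
$$F^\flat=\Pi(\theta_1F),\qquad F^\sharp=\theta_1F-F^\flat .$$
By (3.4), $\partial_RF=\Lambda_*^{-1}(\tau^{in}-(\Lambda-\Lambda_0)\varphi)$. Since $\varphi\in H^{1/2}_{loc}$, Lemmas 2.1 and 2.2 and an integration in time give
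$$\partial_RF^\flat\ \text{ and }\ F^\flat\ \text{ are bounded in }L^2(\{t<7/2\}). \tag{3.5}$$

Put $\psi^\sharp=\psi-1_DF^\flat$. For $t<7/2$, it equals $F^\sharp$ in $D$ and vanishes outside $\overline D$. We denote by $F^\sharp_\lambda$, $\lambda=1,2,4,\dots$, the Littlewood–Paley pieces of $F^\sharp$.

**Lemma 3.2.** *The series $\Phi^\sharp(t)=\sum_\lambda F^\sharp_\lambda(t,s(t))$ has terms $O(\lambda^{-2/5})$. For $t_0\le3$ and every bump $\phi$ of size $r\le1/4$ at $(t_0,s(t_0))$,*
$$|\langle F^\sharp-\Phi^\sharp(t_0),\phi\rangle|+|\langle\psi^\sharp-\Phi^\sharp(t_0)1_D,\phi\rangle|\le Cr^{2/5}. \tag{3.6}$$

**Proof.** *Step 1.* Let $P_0=(t_0,x_0)$ and $d=|x_0-s(t_0)|$. We claim that
$$|F^\sharp_\lambda(P_0)|\le C\lambda^{-2/5}(1+\lambda d)^{C}. \tag{3.7}$$

Call *packet* a function $\lambda^2\phi_0(\lambda(P-P_0))$, with $\hat\phi_0$ in a bounded subset of $C_c^\infty(\mathbb R^2\setminus0)$. Up to errors $O(\lambda^{-\infty})$, packets are preserved by multiplication by smooth functions, and may be cut off to a ball of radius $\lambda^{-1+\epsilon}$. The number $F^\sharp_\lambda(P_0)$ is the pairing of $F$ with two packets. Their frequencies lie respectively in
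$$\mathcal O_-=\{v\le-v_1\}\cup\{|v|\ge4\},\qquad\mathcal O_+=\{v\ge v_1\}\cup\{|v|\ge4\}.$$

The symbol of $\Lambda_+^{-1}$ is smooth on $\mathcal O_-$, and there we use the first identity in (3.4). The symbol of $\Lambda_-$ is smooth on $\mathcal O_+$, and there we use the second. The terms with $\tau^{in}$ are negligible, since they are smooth in $t$ and $|\omega|\sim\lambda$. It remains to estimate
$$\lambda^{-1/2}\langle(\Lambda-\Lambda_0)\varphi,\phi_-\rangle\qquad\text{and}\qquad\lambda^{1/2}\langle(N-N_0)\tau,\phi_+\rangle, \tag{3.8}$$
where $\phi_\pm$ is a packet with frequencies in $\mathcal O_\pm$.

Let $r_0=\lambda^{-1+2\epsilon}+C_0d$, with $C_0$ large. If $r_0\ge1$, then (3.7) is trivial because $F$ has finite order. Otherwise split $\varphi$ and $\tau$ into a piece within distance $r_0$ of $P_0$, and dyadic annuli of radii $r\ge r_0$.

For the central piece, apply Lemma 2.3 at scale $r_0$. By (2.5), the adjoint of $\mathsf P$ maps smooth functions to smooth functions with a fixed loss of derivatives. With (3.3), the two contributions to (3.8) are at most
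$$\lambda^{-1/2}r_0^{-\epsilon}(\lambda r_0)^C\qquad\text{and}\qquad\lambda^{1/2}r_0\,(\lambda r_0)^C .$$
The exponent $C$ does not depend on $\epsilon$ or on the packet. For small $\epsilon$, both are bounded by the right side of (3.7).

For an annulus, rescale by $r$. Let $(T,Y)$ be the displacement from a point of the annulus to a point in the support of the packet. The kernel vanishes unless $|Y|\le2T$, so $T\ge c>0$. Since $0\le\dot s\le c_R$,
$$Y\ge-C/C_0-o(1)\ \text{ on }\operatorname{supp}\varphi,\qquad Y\le c_RT+C/C_0+o(1)\ \text{ on }\operatorname{supp}\tau .$$
Now $T\omega+Yk=k(Y-vT)$, and $v_1>c_R$. Therefore $|T\omega+Yk|\ge c|(\omega,k)|$, on $\mathcal O_-$ in the first case and on $\mathcal O_+$ in the second.

For small $\delta$ this contradicts (2.5), so the kernel is microlocally smooth at these frequencies. The rescaled packet has frequency $\lambda r\ge\lambda^{2\epsilon}$. Hence the annulus contributes $O(\lambda^{-\infty})$, and (3.7) follows.

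*Step 2.* The bound (3.7) also holds for $\lambda^{-1}\nabla F^\sharp_\lambda$ and for $(\lambda^2\Delta^{-1})^lF^\sharp_\lambda$, with the same exponent, since these come from other packets. Let $P_0$ be on the curve. For $\lambda\le1/r$, the oscillation of $F_\lambda^\sharp$ on the support of $\phi$ is at most $C\lambda^{3/5}r$. For $\lambda>1/r$, integration by parts gives
$$|\langle F^\sharp_\lambda,\phi\rangle|\le C\lambda^{-2/5}(\lambda r)^{C-2l}.$$
Summing over $\lambda$ bounds the first term in (3.6). It follows that $\Phi^\sharp$ is Hölder continuous with exponent $2/5$.

*Step 3.* Let $\chi_\varrho$ be a cutoff at scale $\varrho$, equal to 1 for $x\le s(t)-4\varrho$ and to 0 for $x\ge s(t)-\varrho$. For dyadic $\varrho\le r$, the function $(\chi_{\varrho/2}-\chi_\varrho)\phi$ is a sum of $O(r/\varrho)$ bumps of size $O(\varrho)$ at points of the curve, each with weight $(\varrho/r)^2$. These bumps are supported in $D$, and so is $\chi_r\phi$. By Step 2,
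$$|\langle\psi^\sharp-\Phi^\sharp(t_0)1_D,\chi_\varrho\phi\rangle|\le Cr^{2/5}\qquad\text{uniformly in }\varrho .$$

It remains to see that $\psi$ has no part carried by the curve. The pairing of $\psi=\Lambda_-\varphi$ with a bump of size $\varrho$ on the curve involves $\varphi$ only within distance $C\varrho$, by the supports of $\varphi$ and $\Lambda_-$. By (3.3) it is $O(\varrho^{-1/2-\epsilon})$. Hence $\langle\psi,(1-\chi_\varrho)\phi\rangle=O(\varrho^{1/2-\epsilon})$ for fixed $\phi$, and (3.6) follows. ∎

The slow part contains the Rayleigh waves that run with the tip. No argument based on supports applies to them, since the tip may have the same speed. Let $\theta(t)$ be a non-increasing cutoff, equal to 1 for $t\le3/2$ and positive exactly for $t<2$. Set $H=\theta F^\flat$.

**Lemma 3.3.** *$H$ is bounded in $H^{2/5}(\mathbb R^2)$, and $\partial_RH$ is bounded in $L^2(\mathbb R^2)$.*

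**Proof.** The second bound follows from (3.5). Let $\Pi_R$ be a multiplier like $\Pi$, with symbol equal to 1 near $v=c_R$ and supported in $\{0<v<v_1\}$. Put $Y_1=\Pi_R(\theta_1F)$ and $Y=\theta Y_1$. Since $\partial_R$ is elliptic for $v\neq c_R$, the difference $H-Y$ is bounded in $H^1$.

On the support of $\Pi_R$, the operator $\Lambda_-$ is elliptic of order $1/2$. So $\psi\in L^2$ microlocally there, and $\varphi=\Lambda_-^{-1}\psi$. By (3.4) and Lemma 2.2,
$$\theta\,\partial_RY_1=\vartheta'(x)\,Q(\theta\psi)+g_0,\qquad g_0\text{ bounded in }H^1 .$$
Here $Q$ is a multiplier of order 0, supported in the support of $\Pi_R$ and independent of the path. We have
$$\theta\psi=1_DY+1_D(H-Y)+\theta\psi^\sharp .$$
Let $\mathcal X^\alpha=L^2(]-2,2[,H^\alpha(\mathbb R_x))$. Multiplication by $1_D$ is bounded on $\mathcal X^\alpha$ for $0\le\alpha<1/2$, and so is $Q$.

We claim that $Q(\theta\psi^\sharp)$ is bounded in $\mathcal X^{2/5}$. Its dyadic piece at $P_0$ is the pairing of $\theta\psi^\sharp$ with a packet. By (3.6), a bump of size $1/\lambda$ at distance $d'$ from the curve gives at most $C(1+\lambda d')^C$ when paired with $\theta\psi^\sharp$ or $\theta F^\sharp$.

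If $P_0\in D'$, we use that $\psi^\sharp$ is supported in $\overline D$. If $P_0\in D$, we use that $\psi^\sharp-F^\sharp$ is supported in $D'$, and that $F^\sharp$ is microlocally smooth on the support of $Q$. In both cases the decay of the packet bounds the dyadic piece by $C(1+\lambda d)^{-1}$. Its norm in $\mathcal X^0$ is therefore $O(\lambda^{-1/2})$, which proves the claim.

Integrating along the characteristics of $\partial_R$, we obtain
$$Y=\mathcal T\big(\vartheta'\,Q(1_DY)+g_1\big),\qquad\mathcal Tg(t,x)=\int_{-2}^t\frac{\theta(t)}{\theta(t')}\,g\big(t',x-c_R(t-t')\big)\,dt',$$
with $g_1$ bounded in $\mathcal X^{2/5}$. The operator $\mathcal T$ has norm at most 4 on each $\mathcal X^\alpha$.

For small $\delta$, this equation is a contraction both in $\mathcal X^0$ and in $\mathcal X^{2/5}$. Since $Y\in\mathcal X^0$, it is the solution that lies in $\mathcal X^{2/5}$. Together with the bound on $\partial_RY$ in $L^2$, this proves the lemma. ∎

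We can now define the trace. Let $\xi(t)=s(t)-c_Rt$, so that $\dot\xi=-m$. Split $H=H_{\le\nu}+H_{>\nu}$ at frequency $\nu$, and set
$$M_\nu(\xi)=\sup_t|H_{>\nu}(t,\xi+c_Rt)| .$$
We have $M_\nu^p\le p\int|H_{>\nu}|^{p-1}|\partial_RH_{>\nu}|\,dt$. Lemma 3.3 and the embedding $H^{2/5}\subset L^{10/3}$ give
$$\|M_\nu\|_{L^2}\le C\nu^{-1/5},\qquad\|M_\nu\|_{L^{8/3}}\le C. \tag{3.9}$$
Hence the functions
$$\Phi^\nu(t)=\Phi^\sharp(t)+H_{\le\nu}(t,s(t))$$
converge in $L^2(]-1,1[,m\,dt)$ to a limit $\Phi$, with error $O(\nu^{-1/5})$.

**Lemma 3.4.** *For $t<1$, the identities (1.3) and (1.4) hold with $G=\mathcal G(\dot s,\Phi)$.*

**Proof.** *Step 1.* We mollify, as in Duchon and Robert [11], but only in the variables $(t,x)$. Let $\mathsf R(x)$ be the rotation of angle $\vartheta(x)$, let $\rho_\epsilon$ be a mollifier, and put $\mathcal Mu=\mathsf R\,\rho_\epsilon*(\mathsf R^{-1}u)$. Let $\mathcal Z$ be $\zeta\partial_t$ or $Z\cdot\nabla$.

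The commutators of $\mathcal M$ with $\partial_x$ and with the coefficients are $O(\epsilon)$ on $L^2$. All second derivatives of $\mathcal Mu$ are $o(1/\epsilon)$ in $L^2_{loc}$ on each side of $\Gamma$; for $\partial_y^2$ this follows from the equation. Take $\phi=\mathcal M^*\mathcal Z\mathcal Mu$ in (3.2) and integrate by parts. The left side of (1.3) or (1.4) is then the limit of
$$\iint\tau_\epsilon\cdot\mathcal Z\varphi_\epsilon\,dx\,dt,\qquad\tau_\epsilon=\rho_\epsilon*\tau,\quad\varphi_\epsilon=\rho_\epsilon*\varphi . \tag{3.10}$$
The term in which $\mathcal Z$ falls on $\mathsf R$ has been dropped. It tends to the pairing of $\tau$ with a smooth matrix multiple of $\varphi$, which vanishes by (1.2). The integrand in (3.10) is supported in the layer $|x-s(t)|\le2\epsilon$.

*Step 2.* We have $\varphi=\Lambda_-^{-1}\psi$ and $\tau=\Lambda_*\partial_R(F-\psi)$. In the layer, these formulas involve $\psi$ and $F-\psi$ only within distance $C\epsilon$. This follows from their supports, Lemma 2.1, and the inequalities $0\le\dot s\le c_R<c_S$.

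Fix $\nu$ and write $M=M_\nu$. By (3.6), on bumps of size $C\epsilon$ at $(t,s(t))$,
$$\psi=1_D\big(\Phi^\nu(t)+H_{>\nu}\big)+O_\nu(\epsilon^{2/5}),\qquad F-\psi=1_{D'}\big(\Phi^\nu(t)+H_{>\nu}\big)+O_\nu(\epsilon^{2/5}).$$
Moreover $\partial_R1_{D'}=m\,\delta_{x=s(t)}$.

Denote by $\langle\cdot\rangle$ the average of a function of one variable over an interval of radius $C\epsilon$. For $\partial=\partial_t$ or $\partial_x$, we obtain in the layer
$$\epsilon^{1/2}\partial\varphi_\epsilon=A_\epsilon\Phi^\nu(t)+O\big(\langle M\rangle(\xi(t))\big)+O_\nu(\epsilon^{2/5}),$$
$$\epsilon^{1/2}\tau_\epsilon=B_\epsilon\Phi^\nu(t)+O\big(\langle m\,M\circ\xi\rangle(t)\big)+O(q_\epsilon(t))+O_\nu(\epsilon^{2/5}).$$
Here
$$A_\epsilon=\epsilon^{1/2}\partial\Lambda_-^{-1}(\rho_\epsilon*1_D)=O(1),\qquad B_\epsilon=\epsilon^{1/2}\Lambda_+(\rho_\epsilon*1_{D'})=O(\langle m\rangle).$$
The function $q_\epsilon(t)$ is $\epsilon^{-1}$ times the integral of $|\partial_RH_{>\nu}|$ over the ball of radius $C\epsilon$ about $(t,s(t))$. It satisfies $\|q_\epsilon\|_{L^2}\le C\epsilon^{1/2}$.

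*Step 3.* Multiply the two expansions and integrate over the layer. By (3.9), $\langle M\rangle\le C\epsilon^{-3/8}$. Since $3/8<2/5$, all terms containing $q_\epsilon$ or $\epsilon^{2/5}$ tend to zero.

Each other term containing $M$ also contains the factor $m$. By Fubini's theorem and the change of variables $m\,dt=-d\xi$, its upper limit is at most
$$C\big(\|\Phi^\nu\|_{L^2(m\,dt)}+\|M\|_{L^2}\big)\|M\|_{L^2}\le C\nu^{-1/5}.$$

There remains the bounded term with $A_\epsilon B_\epsilon$. Let $t$ be a Lebesgue point of $\dot s$, and $v=\dot s(t)$. After rescaling by $\epsilon$, the function $\rho_\epsilon*1_{D'}$ converges in $C^\infty_{loc}$ to a profile $h(x-vt)$. By (2.3), the integral of this term in $x$ tends to $-\mathcal G(v,\Phi^\nu)$ for $\partial=\partial_x$, and to $v\,\mathcal G(v,\Phi^\nu)$ for $\partial=\partial_t$. If $v=c_R$, both limits are zero, since $\langle m\rangle\to0$.

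We apply dominated convergence and then let $\nu\to\infty$, using $g_j(\dot s)\le Cm$. ∎

Let $\mathcal S$ be the set of motions on $[0,1]$ with $s(0)=0$, extended by constants. It is a compact convex subset of $C([0,1])$. For $s\in\mathcal S$ we write $\|\cdot\|_s$ for the norm of $L^2(]0,1[,(c_R-\dot s)\,dt)$.

**Theorem 3.1.** *In the model geometry, fix data of finite energy.*

1) *For each $s\in\mathcal S$ the weak solution is unique, and $(u,u_t)$ is strongly continuous on $[0,1[$. There is a function $\Phi[s]$ with $\|\Phi[s]\|_s<\infty$ such that (1.3) and (1.4) hold with $G=\mathcal G(\dot s,\Phi[s])$.*

2) *For every $\epsilon>0$ there is a continuous map $\Psi:\mathcal S\to C([0,1],\mathbb R^2)$ such that*
$$\sup_{s\in\mathcal S}\|\Phi[s]-\Psi[s]\|_s\le\epsilon . \tag{3.11}$$

**Proof.** The difference of two solutions, extended by zero to the past and with the crack at rest in the future, is a solution with the regular load $f=0$. By Lemma 3.4 its energy does not increase, so it vanishes. This proves uniqueness, from any initial time. In particular (3.1) holds from any initial time.

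Consider next a regular load. If $s_n\to s$ uniformly, every weak limit of the corresponding solutions is a weak solution for $s$. By uniqueness, $F$ depends continuously on $s$ as a distribution of bounded order. Therefore
$$\Psi[s](t)=\Big(\sum_{\lambda\le\nu}F^\sharp_\lambda+H_{\le\nu}\Big)(t,s(t))$$
is a continuous map. By Lemma 3.2 and (3.9), it satisfies (3.11) for large $\nu$.

The data produced at $t=0$ by regular loads are dense for the norm
$$\|u_0\|_{H^1}+\|u_1\|_{L^2}+\|f\|_{L^1(]0,1[,L^2)} .$$
Indeed, take $u_0$ and $u_1$ in the domain of the elasticity operator for the initial crack. Join them to the zero state at $t=-1$ by a smooth curve in this domain. Then approximate the force required for this curve by a smooth one.

For regular loads, take $Z=\zeta(t)\partial_x$ in (1.4), with $\zeta$ approximating the indicator function of $]0,1[$. Since $g_j(\dot s)\ge cm$, (3.1) gives
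$$\|\Phi[s]\|_s\le C\big(\|u_0\|_{H^1}+\|u_1\|_{L^2}+\|f\|_{L^1L^2}\big), \tag{3.12}$$
where $C$ depends only on $c_S$. Both $u$ and $\Phi[s]$ are linear in the data. So (3.1) and (3.12) extend $\Phi[s]$, the identities (1.3) and (1.4), and the property (3.11) to all data.

Finally, by (1.3), $E$ agrees almost everywhere with an absolutely continuous function $\bar E$. Weak continuity gives $E\le\bar E$ everywhere. Inequality (3.1), started at $t_0$, gives $\bar E(t_0)\le E(t_0)$. So $E$ is continuous, and strong continuity follows from Korn's inequality. ∎

## 4. EXISTENCE: ADMISSIBILITY

In the model geometry we assume that $\kappa$ is defined on $\mathbb R\times[0,c_R]$ and that $\kappa\ge\kappa_0>0$. Define $V(x,\Phi)=0$ if $\mathcal G(0,\Phi)\le\kappa(x,0)$. Otherwise let $V(x,\Phi)$ be the root $v\in\,]0,c_R[$ of
$$\mathcal G(v,\Phi)=\kappa(x,v).$$
By the monotonicity of $g_j$ and $\kappa$, this root is unique and $V$ is continuous. By Theorem 3.1, Griffith's criterion (1.5) is equivalent to
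$$\dot s=V(s,\Phi[s])\quad\text{almost everywhere.} \tag{4.1}$$

The map $s\mapsto\Phi[s]$ depends on the whole history of the crack, and we control it only in a norm that degenerates at the Rayleigh speed. We use the kinetic relation itself to keep the approximate cracks away from that speed.

Let $\Psi_n$ satisfy (3.11) with $\epsilon=1/n$. By Schauder's theorem there is $s_n\in\mathcal S$ such that
$$\dot s_n=V(s_n,\Psi_n[s_n]).$$
After extracting a subsequence, $s_n$ converges uniformly to some $s\in\mathcal S$.

**Theorem 4.1.** *The speeds $\dot s_n$ converge to $\dot s$ in measure, hence almost everywhere along a subsequence. The limit $s$ satisfies (4.1).*

**Proof.** For $n\ge j$ we have
$$\|\Psi_n[s_n]-\Psi_j[s_n]\|_{s_n}\le2/j. \tag{4.2}$$
For $0<\eta<c_R$, let $B_n^\eta=\{\dot s_n>c_R-\eta\}$. The crack $s_n$ moves on this set, so there
$$\kappa_0\le\mathcal G(\dot s_n,\Psi_n[s_n])\le C(c_R-\dot s_n)\,|\Psi_n[s_n]-\Psi_j[s_n]|^2+C\eta\,|\Psi_j[s_n]|^2 .$$
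Since $\mathcal S$ is compact, $\Psi_j$ is bounded on $\mathcal S$. Integration gives $|B_n^\eta|\le Cj^{-2}+C_j\eta$ for $n\ge j$. Thus
$$\lim_{\eta\to0}\ \limsup_{n\to\infty}|B_n^\eta|=0 . \tag{4.3}$$

Outside $B_n^\eta$, inequality (4.2) bounds the $L^2$ norm of $\Psi_n[s_n]-\Psi_j[s_n]$ by $2/(j\sqrt\eta)$. For fixed $j$, the functions $\Psi_j[s_n]$ converge uniformly to $\Psi_j[s]$. We choose first $\eta$ by (4.3), then $j$, and then let $n$ grow. This shows that $\Psi_n[s_n]$ converges in measure to a function $\Phi_\infty$ that is finite almost everywhere, and that $\Psi_j[s]\to\Phi_\infty$ in measure.

By the continuity of $V$, the speeds $\dot s_n$ converge in measure to $V(s,\Phi_\infty)$. Hence
$$\dot s=V(s,\Phi_\infty)<c_R\quad\text{almost everywhere.}$$
The weight in $\|\cdot\|_s$ is therefore positive almost everywhere, and (3.11) shows that $\Psi_j[s]\to\Phi[s]$ in measure. So $\Phi_\infty=\Phi[s]$, and (4.1) holds. ∎

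We return to the body of Section 1 and state the main result.

**Theorem 4.2.** *Let $\Omega$, $\Gamma$ and $\kappa$ be as in Section 1. For all data (1.1) there is an admissible solution $(u,s)$ on an interval $[0,T^*[$. Either $T^*=\infty$, or $s(t)\to x_+$ as $t\to T^*$, that is, the crack crosses the whole body.*

**Proof.** Suppose that the solution is known up to a time $t_0$, with strong continuity at $t_0$. Let $X_0=\gamma(s(t_0))$. Translate, rotate, and divide lengths and times by a small number $\varrho$.

The ball $B_{10}$ about $X_0$ is then contained in $\Omega$. Inside it, $\Gamma$ coincides with a curve satisfying (2.1), obtained by cutting off the curvature. The rescaled toughness is extended outside a neighborhood of the tip so that it stays bounded below. The number $\varrho$ is bounded below as long as $s(t_0)$ stays in a compact subset of $]x_-,x_+[$.

Multiply the state at time $t_0$ and the force by a cutoff equal to 1 on $B_5$ and supported in $B_{10}$. Theorems 3.1 and 4.1 give a motion $s$ and a solution $\tilde u$ in the model geometry satisfying (1.5). Let $\tilde u^0$ be the solution in the model geometry with the same data and the crack at rest. Let $u^0$ be the solution in $\Omega$ with the uncut data and the crack at rest.

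During a rescaled time $1/2$, we have $u^0=\tilde u^0$ in $B_4$. By Lemma 3.1, $\tilde u-\tilde u^0$ is supported in $B_1$. Set
$$u=u^0+(\tilde u-\tilde u^0).$$
Then $u=\tilde u$ in $B_4$ and $u=u^0$ outside $B_1$. By a partition of unity, $u$ is a strongly continuous weak solution in $\Omega$ for the motion $s$.

Away from the tip, $u^0$ satisfies (1.3) and (1.4) with zero right sides. This follows from Step 1 in the proof of Lemma 3.4, since locally either the jump or the traction vanishes. Hence $u$ has the same energy release rate as $\tilde u$, and (1.5) holds.

The difference between the energies of $u$ and $u^0$ equals that between $\tilde u$ and $\tilde u^0$, and the same is true for the work of $f$. With (1.3) and (1.5), this gives (1.6).

Strong continuity allows us to join the new solution to the old one and to repeat the step. If the lengths of the steps have a finite sum $T^*$, then $\varrho$ is not bounded below. Therefore $s(t)\to x_+$ as $t\to T^*$. ∎

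**Remark 4.1.** 1) We do not claim uniqueness for the coupled problem. Equation (4.1) has been solved by a compactness argument of Peano type.

2) The gap $c_R<c_S$ is used in Lemmas 3.2 to 3.4. The proof does not cover antiplane shear, where the limiting speed of the crack is that of the bulk waves.

3) The path is given. Selecting it requires a further criterion, which we do not address.
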